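\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainagain}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{A universal knotted surface in the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knotted surface in $S^4$ is \emph{universal} if every closed, connected, oriented, smooth 4-manifold is a cover of $S^4$ branched along it. We prove that universal surfaces exist. This is the four-dimensional counterpart of Thurston's theorem on universal links. Our surface has six components, and the covers need no branching index larger than two. We also find an orientable surface whose branched covers are exactly the 4-manifolds of signature zero. As a corollary, there is one bridge trisection that lifts to a trisection of every closed, connected, oriented 4-manifold.
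\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A \emph{knotted surface} is a smoothly embedded closed surface $\K\subset S^4$, possibly disconnected or nonorientable. A map from a closed oriented 4-manifold to $S^4$ is a \emph{cover branched along} $\K$ if it is an orientation-preserving covering over $S^4\setminus\K$ and has the form $(z,w)\mapsto(z,w^k)$ near each point lying over $\K$. Here $\K=\{w=0\}$, and $k\geq1$ is the \emph{branching index}. We call $\K$ \emph{universal} if every closed, connected, oriented, smooth 4-manifold is a cover branched along $\K$.

A universal surface would make all 4-manifolds arise from permutation representations of one group. In dimension two, such a description is given by Tait-colored cubic graphs. Such a graph is a triple of fixed-point-free involutions of a finite set. It induces a closed surface, and all closed surfaces occur. Meier, Thompson, and Zupan~\cite{MTZ} showed that each of these graphs is the 1-skeleton of a bridge trisection of an unknotted surface. In dimension three, Thurston~\cite{Thurston} found a universal link, and Hilden, Lozano, and Montesinos~\cite{HLM} showed that even the figure-eight knot is universal.

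In dimension four, the known representation theorems either use a singular branch set or let the branch set depend on the manifold. Alexander's covers~\cite{Alexander} are branched along the 2-skeleton of a simplex. Piergallini~\cite{Piergallini} represented every closed oriented 4-manifold as a 4-fold cover branched along some immersed surface, and Iori and Piergallini~\cite{IP} made the surface embedded by adding a fifth sheet. Piergallini and Zuddas~\cite{PZ} constructed a ribbon surface in $B^4$ that is universal for 4-manifolds built from handles of index at most two. This line of work raised the question of whether $S^4$ contains a universal surface. We answer it.

\begin{theorem}\label{main}
There is a six-component knotted surface $\U\subset S^4$ such that every closed, connected, oriented, smooth 4-manifold is a cover of $S^4$ branched along $\U$, with all branching indices at most two.
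\end{theorem}

A cover branched along an orientable surface has signature zero~\cite{Viro}, so $\U$ is necessarily nonorientable. The signature is the only obstruction to using an orientable surface.

\begin{theorem}\label{orientable}
There is an orientable knotted surface $\U_0\subset S^4$ whose connected branched covers are exactly the closed, connected, oriented, smooth 4-manifolds of signature zero.
\end{theorem}

The proof uses immersion theory and does not rely on the earlier representation theorems. Given $X$, we choose a characteristic surface $R\subset X$ that covers a fixed surface $F\subset S^4$. We then try to immerse the rest of $X$ in $S^4$. This succeeds outside a collection of balls, and we fill those balls with maps branched along unknotted 2-spheres. If $X$ is first made very large, then finitely many local models suffice, independently of $X$. All the branching therefore lies over one immersed surface. Finally, we remove the double points of this surface by attaching tubes, routed so that they do not change any of the covering manifolds.

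Two earlier ideas shaped these steps. The filling step is a smooth relative of Alexander's device of mapping a simplex onto the complement of a simplex~\cite{Alexander}. The use of extra sheets to remove double points is due to Iori and Piergallini~\cite{IP}. Our construction differs from theirs, since it must change the branch surface in one way that serves all covers at once.

Every knotted surface has a bridge trisection~\cite{MZ}, and Theorem~\ref{main} gives a four-dimensional version of the correspondence between colored graphs and surfaces. By an \emph{$n$-colored graph} we mean a finite connected graph, with loops allowed, whose edges have colors $1,\dots,n$ and in which each vertex meets exactly one edge of each color. It \emph{satisfies} a word in the colors if that word describes a closed walk from every vertex.

\begin{corollary}\label{graphs}
There is a bridge trisection $\mathcal T$ in $S^4$ such that every closed, connected, oriented, smooth 4-manifold has a trisection lifted from $\mathcal T$. Moreover, there are an integer $n$ and a finite list of words such that every $n$-colored graph satisfying these words induces such a 4-manifold, and all such 4-manifolds occur.
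\end{corollary}

The surface $\U$ comes from a compactness argument, so we obtain neither a diagram of it nor a bound on its genus. We also do not determine the least possible number of components. We show that at least three are needed, and that five suffice if larger branching indices are allowed.

\begin{question}
Is there a universal surface with three or four components?
\end{question}

Section~\ref{prelim} collects background on branched immersions, framings, and bounded geometry. Section~\ref{ops} introduces four operations: neck addition, filling, tubing, and routing. Section~\ref{mainproof} contains the proofs of the results above. In Section~\ref{examp}, two examples give the lower bound on the number of components.

\section{Preliminaries}\label{prelim}

Everything is smooth, all 4-manifolds are oriented, and immersions between them preserve orientation. ``Near'' a set means on some neighborhood of it.

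\subsection{Branched immersions}

A map $f\colon M^4\to S^4$ is a \emph{branched immersion} if, in oriented charts about each point, it is the identity or $(z,w)\mapsto(z,w^2)$. Its critical points form a surface $R(f)\subset M$.

A \emph{nodal surface} $S\subset S^4$ is the image of an immersed closed surface whose only singularities are transverse double points, called \emph{nodes}. Embedded surfaces are in \emph{general position} if they meet transversely and have no triple points. A right action of $\pi_1(S^4\setminus S)$ on a finite set of \emph{sheets} is \emph{admissible} if every meridian acts as a product of disjoint transpositions (possibly none), and the two meridians at each node have disjoint supports.

Suppose $X$ is closed and $f\colon X\to S^4$ is a branched immersion with $f(R(f))\subset S$. Then $f$ is a finite covering over $S^4\setminus S$. Its monodromy is admissible, since near a point over a node $f$ is branched along at most one of the two branches of $S$. Conversely, an admissible action determines such a pair $(X,f)$, and determines $X$ up to diffeomorphism. We call $X$ the \emph{total space} of the action. If $S$ has no nodes, then $f$ is a cover branched along $S$ with indices at most two.

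\subsection{Normal Euler numbers}

The normal bundle $\nu$ of a closed surface $R$ in an oriented 4-manifold has $w_1(\nu)=w_1(R)$. For connected $R$, such plane bundles, with oriented total space, are classified by their twisted Euler number, denoted $e(R)$ for the normal bundle. The two unknotted projective planes $P^\pm\subset S^4$ have $e(P^\pm)=\pm2$. A local connected sum with $P^\pm$ lowers $\chi(R)$ by one, changes $e(R)$ by $\pm2$, and preserves the mod 2 homology class. We fix disjoint surfaces
\[F_+=P^+\#P^+\#P^-\qquad\text{and}\qquad F_-=P^-\#P^-\#P^+\]
in $S^4$, so that $\chi(F_\pm)=-1$ and $e(F_\pm)=\pm2$. We also fix an unknotted orientable surface $F_0$ of genus two.

A surface $R$ in a closed 4-manifold $X$ is \emph{characteristic} if it is dual to $w_2(X)$. In that case $X\setminus R$ has a spin structure that extends across no component of $R$. The class $w_2(X)$ has an integral lift, so connected oriented characteristic surfaces exist. They satisfy $e(R)\equiv\sign(X)\pmod 8$. See~\cite{GS,KT}.

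\subsection{Stable framings}

A \emph{stable framing} of $M^4$ is a pair $\sigma=(f,A)$, where $f\colon M\to\R^5$ is a function and $A$ is an $\R^5$-valued 1-form, such that
\[\det\big(f(x),A(e_1),\dots,A(e_4)\big)>0\]
for each positive basis $e_1,\dots,e_4$ of each $T_xM$. Equivalently, it is an oriented trivialization of $\R\oplus TM$. It is \emph{holonomic} where $A=df$, and there $f/|f|$ is an immersion into $S^4$. Conversely, an immersion into $S^4\subset\R^5$ gives a holonomic stable framing.

The determinant condition is open and invariant under orientation-preserving diffeomorphisms. Thus the local $h$-principle of Hirsch and Gromov applies, with its relative and parametric forms; see~\cite{Hirsch,Gromov} and~\cite[Section~7.2]{EM}.

\begin{theorem}\label{hp}
Let $K$ and $C$ be compact subcomplexes of a smoothly triangulated 4-manifold, with $\dim K\leq3$.
\begin{enumerate}
\item A stable framing that is holonomic near $C$ can be made holonomic near $K\cup C$ by a change supported in any given neighborhood of $K$ and away from $C$.
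\item If two holonomic stable framings near $K$ are homotopic through stable framings, then on a smaller neighborhood they are homotopic through holonomic ones.
\end{enumerate}
\end{theorem}

\subsection{Bounded geometry}\label{bg}

A complete Riemannian 4-manifold $W$, possibly with infinitely many components, has \emph{bounded geometry} if its injectivity radius is bounded below and its curvature and each covariant derivative of its curvature are bounded. Let $B_\rho\subset\R^4$ be the closed ball of radius $\rho$. After one rescaling of the metric, oriented normal coordinates at the points of a maximal 1-separated set give charts $\phi_i\colon B_3\to W$ with the following standard properties~\cite{Eichhorn,Shubin}.
\begin{enumerate}
\item The sets $\phi_i(B_1)$ cover $W$.
\item The metric coefficients, their inverse matrix, and the transition maps have derivatives of each order bounded independently of the charts.
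\item The number of charts meeting any one chart is bounded. Hence the charts can be divided into finitely many \emph{classes}, each consisting of charts with disjoint images.
\end{enumerate}
A stable framing is \emph{bounded} if, uniformly in these charts, its derivatives of each order $k\geq0$ are bounded and its determinant is bounded away from zero. One may equivalently use covariant derivatives and orthonormal bases.

\section{Operations on branched immersions}\label{ops}

We describe four operations. The first two will be used to construct branched immersions, and the last two to turn a nodal branch surface into an embedded one.

\subsection{Neck addition}\label{necks}

Let $f\colon M\to S^4$ be a branched immersion, where $M$ may be disconnected. Suppose $\Delta_1$ and $\Delta_2$ are disjoint 3-balls in $\Int M\setminus R(f)$ that map diffeomorphically onto the same 3-ball $\Delta$. Cut $M$ along both, and reglue the four sides crosswise. This gives a branched immersion with one new critical sphere, which maps diffeomorphically onto the unknotted sphere $\pd\Delta$.

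The double cover of a 4-ball branched along an unknotted sphere in its interior is $S^3\times I$. So the new manifold is obtained from $M$ by removing two 4-balls and inserting $S^3\times I$. We call this piece a \emph{neck}. The two copies of $\Delta$ in it form a \emph{belt sphere} $S^3\times\{\mathrm{pt}\}$.

When $\Delta_2$ lies in a separate copy of $S^4$, mapped by the identity, we say that we \emph{add a sheet} along $\Delta_1$. This replaces the other part of the domain by its connected sum with $S^4$, so it does not change that part up to diffeomorphism relative to the boundary.

\subsection{Filling}

Let $H$ be a 4-ball and let $g$ be an immersion into $S^4$ defined near $\pd H$. A \emph{filling} of $g$ is a branched immersion $H\to S^4$ that equals $g$ near $\pd H$ and whose critical set is a finite union of 2-spheres, each mapped diffeomorphically onto an unknotted sphere. We call the images the \emph{branch spheres}. Different branch spheres may intersect.

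\begin{lemma}\label{fill}
Let $H\subset\R^4$ be a smooth closed 4-ball, and let $(f,A)$ be a stable framing near $H$ that is holonomic near $\pd H$. Then $f/|f|$ has a filling. By a change supported near its critical set, the branch spheres of any filling can be put in general position with each other and with any given finite collection of surfaces in general position.
\end{lemma}

\begin{proof}
Identify $H$ with the unit ball, and use polar coordinates on a two-sided collar of $S^3=\pd H$. A \emph{box} is a set $V=D\times[1-\eta,1+\eta]$ in this collar, with $D\subset S^3$ a round 3-ball.

\smallskip
\emph{Claim.} Suppose an immersion $g$ of the collar has a filling and embeds a box $V$. If $\psi$ is a diffeomorphism supported in $\Int V$, then $g\circ\psi$ has a filling.
\smallskip

Choose a slightly smaller ball $D'\subset\Int D$ with $\supp\psi\subset\Int D'\times(1-\eta,1+\eta)$. Choose $0<\theta<\eta/2$ so that the filling equals $g$ on $S^3\times[1-2\theta,1]$. Add a sheet along $D'\times\{1-\theta\}$. In the resulting 4-ball, the region $\Int D'\times[1-\theta,1]$ of the old ball is attached to the region $g(\Int D'\times(1-\eta,1-\theta])$ of the new sheet. Their union is an open subset, identified with $\Int D'\times(1-\eta,1]$, on which the map is $g$.

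Replace the map on this subset by $g\circ\psi$. The change has compact support in the subset and does not affect the critical set. The result is a filling of $g\circ\psi$, proving the claim.

Now let $g_0$ be an embedding of a neighborhood of $H$ in $S^4$, and let $g_1=f/|f|$. The stable framings of $g_0$ and $g_1$ near $S^3$ both extend over $H$, so they are homotopic. By Theorem~\ref{hp}(2), there is a path of immersions $g_t$ of a collar of $S^3$ joining them. By compactness, there are boxes $V_1,\dots,V_l$ whose interiors cover $S^3$, such that every $g_t$ embeds a fixed neighborhood of each $V_i$. Fix functions $\rho_i\geq0$, supported in $\Int V_i$, whose sum is one near $S^3$.

If $|s-t|$ is small, then $g_s=g_t\circ\psi$ near $S^3$, for a diffeomorphism $\psi$ that is $C^1$-close to the identity and supported where $\sum\rho_i=1$. To find $\psi$, compose $g_s$ with local inverses of $g_t$ and cut off. The maps
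\[\Psi_i=\mathrm{id}+(\rho_1+\dots+\rho_i)(\psi-\mathrm{id})\]
are diffeomorphisms close to the identity, with $\Psi_0=\mathrm{id}$ and $\Psi_l=\psi$. Moreover, $g_t\circ\Psi_{i-1}$ embeds $V_i$, and $\Psi_{i-1}^{-1}\circ\Psi_i$ is supported in $\Int V_i$. By $l$ applications of the claim, $g_s$ has a filling whenever $g_t$ does. The required bound on $|s-t|$ is uniform, and $g_0$ has a filling. Hence so does $g_1$.

For the last assertion, a small neighborhood of each critical sphere double covers a tubular neighborhood of its image. On that neighborhood alone, compose the filling with a small generic diffeomorphism supported in the tubular neighborhood. Do this for one sphere at a time.
\end{proof}

\subsection{Tubing}

Let $S$ be a nodal surface, and let $\gamma$ be an arc that meets $S$ only in its endpoints and is not tangent to $S$ there. Suppose the endpoints are both nodes or both ordinary points. Let $L$ be the Hopf link in the first case and the unknot in the second. A regular neighborhood $B$ of $\gamma$ meets $S$ in two cones on $L$, one in each half of $B$.

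Identify $B$ with $D^3\times[-1,1]$ so that $S\cap\pd B=L\times\{\pm1\}$, with $L\subset\Int D^3$. In the nodal case, we may prescribe which branch at one end is matched with which branch at the other. This is because the unoriented Hopf link is amphichiral and its components can be interchanged. \emph{Tubing along $\gamma$} replaces $S\cap B$ by $L\times[-1,1]$. If $S$ is oriented, this can be done compatibly with the orientation, provided in the nodal case that the two nodes have opposite signs.

We call $\gamma$ \emph{compatible} with an admissible action if matched meridians at its two ends, compared along $\gamma$, act by the same permutation. Each transposition of one of these meridians then gives two lifts of $\gamma$ with the same endpoints. We call their union a \emph{loop over $\gamma$}.

\begin{lemma}\label{tube}
If $\gamma$ is compatible with an admissible action, then the covering outside $B$ extends to one with admissible monodromy for the tubed surface. The new total space is obtained from the old one by surgery on the loops over $\gamma$.
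\end{lemma}

\begin{proof}
The two meridians at a node have disjoint supports. By compatibility, each component of the preimage of $B$ is therefore either a copy of $B$ or the double cover of $B$ branched along two matched disks. The latter is a neighborhood $S^1\times B^3$ of a loop over $\gamma$. Replace it by the double cover of $B$ branched along the corresponding annulus in $L\times[-1,1]$. This restricts to the same cover of $\pd B$. Since each component of $L$ is unknotted, the new piece is $(S^2\times I)\times[-1,1]\cong S^2\times D^2$.
\end{proof}

We will undo these surgeries by the usual cancellation of handles.

\begin{lemma}\label{cancel}
Let $\Sigma_1,\dots,\Sigma_N$ be disjoint 3-spheres and $\ell_1,\dots,\ell_N$ disjoint loops in an oriented 4-manifold. Suppose $\ell_i$ meets $\Sigma_i$ once, transversely, and misses $\Sigma_j$ for $j\neq i$. Then surgery on all the loops, with any gluing maps, gives the same manifold as cutting along all the spheres and capping off with balls.
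\end{lemma}

\begin{proof}
A regular neighborhood of $\Sigma_i\cup\ell_i$ is a punctured $S^1\times S^3$. Cutting and capping turns it into a 4-ball. So does surgery on $\ell_i$, because every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$~\cite{Gluck}.
\end{proof}

\subsection{Routing}\label{routing}

To make an arc compatible, we need to control the sheets on which its lifts end. Three extra components are enough for this.

Let $S$ be a nodal surface, and put $\pi=\pi_1(S^4\setminus S)$. In a 4-ball disjoint from $S$, choose disjoint 3-balls $\Delta_a,\Delta_b,\Delta_c$, and let $O$ be the union of their boundary spheres. The group of $S\cup O$ is $\pi*\langle a,b,c\rangle$, where $a,b,c$ are meridians of $O$. For $l\geq1$, let $t_l=abab\cdots$ be the alternating word with $l$ letters, and define
\[c_l=t_l\,c\,t_l^{-1}.\]

Suppose we are given an admissible action of $\pi$ on $\Omega$, with total space $X$, and permutations $u_1,\dots,u_m$ of $\Omega$ with $u_l^2=1$. Define an admissible action of the larger group on $\Omega\times\{0,\dots,m\}$ as follows. We refer to $\Omega\times\{l\}$ as \emph{level $l$}.
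\begin{itemize}
\item The group $\pi$ acts as given on level $0$, and trivially on the other levels.
\item The element $a$ exchanges levels $2j$ and $2j+1$, and $b$ exchanges levels $2j+1$ and $2j+2$. Both preserve the $\Omega$-coordinate and fix any unpaired level.
\item The element $c$ fixes level $0$ and acts by $u_l$ on level $l\geq1$.
\end{itemize}

When representing a word in elements of $\pi$ and the $c_l$ by a path, we always take the path to cross $\Delta_c$ exactly once, transversely, for each letter $c_l$.

\begin{lemma}\label{route}
The element $c_l$ acts on level $0$ by $u_l$. The new total space is obtained from $X$ by adding one neck for each transposition $(i\ j)$ of each $u_l$, joining the components that contain the sheets $i$ and $j$. A lift of $c_l$ starting on level $0$ crosses the belt sphere of this neck once if it starts on $i$ or $j$. No other lift from level $0$ of a loop $c_{l'}$, or of a loop in $\pi$, meets that belt sphere.
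\end{lemma}

\begin{proof}
Begin with $X$ and one copy of $S^4$ for each sheet on a positive level. Each transposition of $a$, $b$, or $c$ adds a neck. The necks of $a$ and $b$ attach a chain of 4-spheres to each sheet of $X$, so after adding them we again have $X$. The remaining necks are those of $c$, and their belt spheres lie over $\Delta_c$. All the assertions now follow from the fact that $t_l$ takes $(i,0)$ to $(i,l)$.
\end{proof}

\section{Proof of the main theorem}\label{mainproof}

We first construct a nodal surface that serves for all 4-manifolds, and then remove its nodes. The uniformity comes from the next proposition.

\begin{proposition}\label{uniform}
Let $W$ have bounded geometry, and let $G\subset W$ be closed. Let $(f,A)$ be a bounded stable framing of $W$ that is holonomic within some fixed positive distance of $G$. Let $F\subset S^4$ be a knotted surface. Then there are finitely many unknotted spheres $Z_1,\dots,Z_s$, in general position with each other and with $F$, and a branched immersion $g\colon W\to S^4$, such that
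\begin{enumerate}
\item $g=f/|f|$ near $G$, and
\item $g$ maps each component of $R(g)$ diffeomorphically onto some $Z_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $0<\epsilon<1$. A \emph{datum} is a pair $(\sigma,\Gamma)$, where $\Gamma\subset B_3$ is closed and $\sigma$ is a stable framing of $B_3$ that is holonomic on the open $\epsilon$-neighborhood $N_\epsilon(\Gamma)\subset B_3$. We use the $C^\infty$ topology for $\sigma$ and the Hausdorff topology for $\Gamma$, with the empty set isolated.

\smallskip
\emph{Step 1: A model for one datum.} Let $(\hat\sigma,\hat\Gamma)$ be a datum, with $\hat\sigma=(\hat f,\hat A)$. Divide $\R^4$ into cubes of diameter less than $\epsilon/4$, and consider the closed cubes that meet $B_1$. Let $C$ be the union of those contained in $N_\epsilon(\hat\Gamma)$, and let $Q$ be the union of the others. Then $Q$ has distance at least $3\epsilon/4$ from $\hat\Gamma$.

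By Theorem~\ref{hp}(1), there is a stable framing $\hat\sigma'=(\hat f',\hat A')$ that is holonomic near $C$ and near the 3-skeleton of $Q$. We may take it to equal $\hat\sigma$ on $N_{\epsilon/2}(\hat\Gamma)$ and outside a compact subset of $\Int B_2$. In the interior of each cube of $Q$, choose a smooth ball $H_j$, large enough that $\hat\sigma'$ is holonomic near
\[P=(C\cup Q)\setminus\textstyle\bigcup_j\Int H_j.\]
By Lemma~\ref{fill}, choose a filling of $\hat f'/|\hat f'|$ on each $H_j$. Finally, choose a function $\zeta$ that equals one near $P$ and has compact support in an open subset of $\Int B_2$ where $\hat\sigma'$ is holonomic. We call these choices a \emph{model}.

\smallskip
\emph{Step 2: One model serves all nearby data.} For a datum $((f,A),\Gamma)$ close to $(\hat\sigma,\hat\Gamma)$, put $D=(A-df)-(\hat A-d\hat f)$, and define $\sigma'=(f',A')$ by
\begin{equation}\label{transplant}
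f'=f+(\hat f'-\hat f),\qquad A'=A+(\hat A'-\hat A)-\zeta D.
\end{equation}
Then $\sigma'$ is close to $\hat\sigma'$. On a small enough neighborhood of the model datum, $\sigma'$ is therefore a stable framing, with a fixed positive lower bound on its determinant. We have
\[A'-df'=(\hat A'-d\hat f')+(1-\zeta)D,\]
so $\sigma'$ is holonomic on the fixed neighborhood of $P$ where $\zeta=1$.

We may assume that $N_{\epsilon/4}(\Gamma)\subset N_{\epsilon/2}(\hat\Gamma)$. On $N_{\epsilon/4}(\Gamma)$ we then have $D=0$ and $\hat\sigma'=\hat\sigma$. Thus the framing is unchanged there, as it is outside $B_2$. Also, the balls $H_j$ miss $\Gamma$.

The chosen filling on $H_j$ equals $\hat f'/|\hat f'|$ on a closed collar of $\pd H_j$. Fix a function $\kappa$ on this collar that is one near $\pd H_j$ and zero near the other end. On the collar, replace the filling by the normalization of $\hat f'+\kappa(f-\hat f)$. If the neighborhood of data is small enough, this is still an immersion. So $f'/|f'|$ has a filling on $H_j$ with \emph{exactly the same branch spheres} as the model.

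\smallskip
\emph{Step 3: Induction over the classes of charts.} Number the classes of Section~\ref{bg} from $1$ to $r$. Let $\sigma_0$ be the given framing of $W$, and let $G_0=G$. For $k=1,\dots,r$, we construct a bounded stable framing $\sigma_k=(f_k,A_k)$, a closed set $G_k\supset G_{k-1}$, and a locally finite family of disjoint closed balls called \emph{holes}, containing the earlier holes, such that:
\begin{itemize}
\item $\sigma_k=\sigma_{k-1}$ near $G_{k-1}$, and $\sigma_k$ is holonomic within a fixed positive distance of $G_k$;
\item each hole misses $G_0$, has its boundary in $G_k$, and carries a filling of $f_k/|f_k|$ obtained from one of finitely many models;
\item $G_k$ and the holes together cover $\phi_i(B_1)$ for all charts of class at most $k$.
\end{itemize}

In the charts of class $k$, the pair $(\sigma_{k-1},G_{k-1})$ gives data, all for one value of $\epsilon$. Since $\sigma_{k-1}$ is bounded, the Arzel\`a--Ascoli theorem and compactness of the Hausdorff topology show that these data have compact closure. Note that their limits are again data. Hence finitely many of the neighborhoods from Step~2 cover them.

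In each chart of class $k$, apply~\eqref{transplant} with one of these finitely many models. The charts are disjoint, so this defines $\sigma_k$. It is bounded because the transition maps are uniformly bounded and only finitely many models occur. Let $G_k$ be the union of $G_{k-1}$ with the sets $\phi_i(P)$. The first condition follows from Step~2.

Each new ball $\phi_i(H_j)$ misses $G_{k-1}$, and so misses the boundaries of the old holes. It therefore lies inside an old hole or is disjoint from all of them. Discard it in the first case, and make it a hole in the second. The old fillings remain valid, since the framing has not changed near $G_{k-1}$. This completes the induction.

Define $g$ by the fillings on the holes and by $f_r/|f_r|$ elsewhere. Only finitely many model fillings have been used. The last assertion of Lemma~\ref{fill} puts their branch spheres in general position without affecting the collars.
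\end{proof}

For the next three results, there are two cases. In the \emph{general case}, $F=F_+\cup F_-$ and $X$ is any closed, connected, oriented 4-manifold. In the \emph{orientable case}, $F=F_0$ and we assume in addition that $\sign(X)=0$.

\begin{lemma}\label{surface}
There is a characteristic surface $R\subset X$ with $e(R)=-\sign(X)$ and a covering map $q\colon R\to F$ such that, on each component of $R$, the pullback of the normal bundle of $F$ has twice the Euler number of the normal bundle of $R$.
\end{lemma}

\begin{proof}
In the general case, start with a connected oriented characteristic surface $\Sigma$. Choose a large integer $n_+\equiv-\sign(X)\pmod 4$, and put $n_-=n_++\sign(X)$. Since $\chi(\Sigma)$ is even and $e(\Sigma)\equiv-n_+\pmod4$, the equations
\[\alpha+\beta=n_++\chi(\Sigma),\qquad 2\alpha-2\beta=n_+-e(\Sigma)\]
have a solution in positive integers. Let $R_+$ be the sum of $\Sigma$ with $\alpha$ copies of $P^+$ and $\beta$ copies of $P^-$. In a ball disjoint from $R_+$, let $R_-$ be the sum of $n_-/4+1$ copies of $P^+$ and $3n_-/4+1$ copies of $P^-$. Then
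\[\chi(R_\pm)=-n_\pm\qquad\text{and}\qquad e(R_\pm)=\pm n_\pm.\]
The surface $F_\pm\cong T^2\#\RP^2$ has a connected nonorientable cover of every degree, obtained by unwrapping the torus. So $R_\pm$ covers $F_\pm$ with degree $n_\pm$, and the pulled-back Euler number is $\pm2n_\pm$. Take $R=R_+\cup R_-$.

In the orientable case, the intersection form is either even or isomorphic to $k\langle1\rangle\oplus k\langle-1\rangle$. In both cases it has a characteristic vector of square zero. Characteristic vectors differ by even vectors, so this one comes from an integral lift of $w_2(X)$. Represent the dual class by a connected oriented surface $R$ of genus at least two. Then $R$ covers $F_0$, and both Euler numbers vanish.
\end{proof}

Let $N$ be a closed tubular neighborhood of $R$, let $N(F)$ be a fixed one of $F$, and put $M=X\setminus\Int N$.

\begin{lemma}\label{framing}
There is a branched immersion $f_0\colon N\to N(F)$ with $R(f_0)=R$ and $f_0|_R=q$, restricting to a covering $\pd N\to\pd N(F)$, such that the stable framing it induces along $\pd N$ extends over $M$.
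\end{lemma}

\begin{proof}
Let $\nu$ be the normal bundle of $R$. The map $w\mapsto w^2$ commutes with complex conjugation, so it defines a plane bundle $\nu^{(2)}$ and a fiberwise squaring map $\mathrm{sq}\colon\nu\to\nu^{(2)}$. The Euler number of $\nu^{(2)}$ is twice that of $\nu$. By Lemma~\ref{surface}, $q$ extends to an orientation-preserving covering $\bar q\colon N^{(2)}\to N(F)$, where $N^{(2)}$ is the disk bundle of $\nu^{(2)}$. We first try $f_0=\bar q\circ\mathrm{sq}$.

Let $\mathfrak s_0$ be the spin structure along $\pd N$ pulled back from $S^4$. Along the boundary of a normal disk, the derivative of $w^2$ makes one full rotation, so $\mathfrak s_0$ does not extend over that disk. Since $R$ is characteristic, $M$ has a spin structure $\mathfrak s$ with the same property. Their difference in $H^1(\pd N;\Z/2)$ vanishes on the circle fibers. It therefore comes from a class in $H^1(R;\Z/2)$, dual to a closed 1-manifold $C\subset R$.

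Over a tubular neighborhood of $C$, the space $N^{(2)}$ is a bundle over $C$ with fiber $[-1,1]\times D^2$. The fibers can be oriented consistently, because $C$ and $N^{(2)}$ are orientable. Let $\tau$ rotate $\{t\}\times D^2$ through the angle $\pi(1+t)$, smoothed symmetrically at the ends. Reversing both $t$ and the orientation of $D^2$ gives the same rotation, so $\tau$ is well defined. Extend it by the identity to $N^{(2)}$. Pulling back by $\tau$ changes a spin structure by the class dual to $C$. We may thus replace $f_0$ by $\bar q\circ\tau\circ\mathrm{sq}$ and assume that $\mathfrak s_0$ extends over $M$.

Since $\pi_2(SO(5))=0$ and $M$ is connected, the stable framing now extends over $M$ minus a point. Let $E$ be the rank five bundle over $X$ formed by gluing $\R\oplus TM$ to the trivial bundle $\R\oplus f_0^*TS^4$ over $N$, using $df_0$. The remaining obstruction lies in $\pi_3(SO(5))\cong\Z$, and it vanishes exactly when $p_1(E)=0$. We claim that
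\begin{equation}\label{pone}
\langle p_1(E),[X]\rangle=\langle p_1(X),[X]\rangle+3e(R).
\end{equation}

Over $N$, the bundles $TX$ and $f_0^*TS^4$ are the pullbacks of $TR\oplus\nu$ and $TR\oplus\nu^{(2)}$. Up to homotopy, their identification over $\pd N$ is the identity on $TR$ and multiplication by the fiber coordinate $w$ on $\nu$. The difference of the Pontryagin classes thus comes from a class in $H^4(N,\pd N)$, which we can evaluate on the orientation double cover of $R$. There $\nu$ is a complex line bundle, with Euler class $x$ and Thom class $u$. The bundle $\nu^{(2)}$ is the tensor product of $\nu$ with a line bundle trivialized on $\pd N$ by $w$, whose relative Chern class is $u$. Since $u^2=xu$, the difference is
\[(x+u)^2-x^2=3xu.\]
This proves~\eqref{pone}. By the signature theorem, its right side is $3\sign(X)+3e(R)=0$.
\end{proof}

\begin{proposition}\label{nodal}
In each case there are unknotted spheres $Z_1,\dots,Z_s$, in general position with each other and with $F$, such that every $X$ admits a branched immersion $f\colon X\to S^4$ with $f(R(f))\subset F\cup Z_1\cup\dots\cup Z_s$.
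\end{proposition}

\begin{proof}
We apply Proposition~\ref{uniform} to all the manifolds at once. Put $Y_0=\pd N(F)$, and fix a metric $h$ on it. The inclusion of a collar $Y_0\times(-1,1)\subset S^4$, with coordinate $t$ increasing away from $F$, gives a holonomic stable framing. Keep it on $|t|\leq1/2$, and extend it over $Y_0\times\R$ so that on each of the regions $t\leq-1$ and $t\geq1$ it is independent of $t$ and orthonormal for $dt^2+h$.

Given $X$, take $M$ and $f_0$ as in Lemma~\ref{framing}, with $f_0$ a product in collar coordinates near $Y=\pd M$. Pull $h$ and the framing back to $Y\times\R$ by the covering $Y\to Y_0$. Choose a metric $g_M$ on $M$ that is $dt^2+h$ near the boundary. By Lemma~\ref{framing}, the framing on $t\geq1$ extends to an orthonormal stable framing of $M$, independent of $t$ near the boundary.

For $\lambda\geq1$, choose $T$ and a nondecreasing function $\varphi$ that is zero for $t\leq1$ and equals $\log\lambda$ for $t\geq T-1$. By taking $T$ large, we can bound each derivative of $\varphi$ of positive order independently of $\lambda$. Form the complete manifold
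\[W_X=\big(Y\times(-\infty,T]\big)\cup M,\]
with metric $dt^2+e^{2\varphi(t)}h$ on the cylinder and $\lambda^2g_M$ on $M$. Multiply the 1-form of the framing by $e^{\varphi}$ on vectors tangent to $Y$, and by $\lambda$ on $M$. The framing is then still orthonormal on $t\geq1$ and on $M$.

On the cylinder, the geometry and the framing satisfy bounds independent of $X$ and $\lambda$. To see this near a level $t_0$, lift a fixed finite atlas of $Y_0$ and dilate its coordinates by $e^{\varphi(t_0)}$. On $M$, as $\lambda\to\infty$, the injectivity radius stays bounded below by a constant independent of $X$. The curvature, its covariant derivatives, and the covariant derivatives of positive order of the framing all tend to zero there.

There are only countably many closed oriented smooth 4-manifolds. List the relevant ones as $X_1,X_2,\dots$. For $X_n$, choose $\lambda$ large enough that the injectivity bound holds and that the curvature and all these derivatives of order at most $n$ have norm at most one on $M$. In each order, only finitely many $X_n$ are then exempt from this bound. Thus $W=\bigsqcup_nW_{X_n}$ has bounded geometry, and its stable framing is bounded.

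Let $G\subset W$ be the union of the hypersurfaces $Y\times\{0\}$. Proposition~\ref{uniform} gives spheres $Z_1,\dots,Z_s$ and a branched immersion $g\colon W\to S^4$. For each $X$, the part $(Y\times[0,T])\cup M$ of $W_X$ is a copy of $M$. The restriction of $g$ to it fits together with $f_0$ on $N$ to give the required map.
\end{proof}

\begin{proposition}\label{embedded}
Let $F$ be a knotted surface with $k$ components, and let $Z_1,\dots,Z_s$, $s\geq1$, be unknotted spheres in general position with each other and with $F$. Put $S=F\cup Z_1\cup\dots\cup Z_s$. Then there is a knotted surface $\U$ with $k+4$ components such that every connected total space of an admissible action for $S$ is also the total space of an admissible action for $\U$. If $F$ is orientable, then $\U$ can be chosen orientable.
\end{proposition}

\begin{proof}
\emph{The surface.} We obtain $\U$ by tubing the surface $S\cup O$ of Section~\ref{routing} along disjoint arcs, chosen without reference to any action. Each arc runs from a point of $S$ to the basepoint, around a loop, and out to another point of $S$. Each element $c_l$ will be used at most once in all of these loops.

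Call the components of $F$ and the spheres $Z_j$ the \emph{pieces} of $S$. Two closed surfaces in $S^4$ meet in an even number of points, and algebraically zero times if both are oriented. So we can pair up the nodes between each two pieces. If $F$ is orientable, orient all the pieces and pair nodes of opposite sign.

For each pair $p,p'$, choose paths to the basepoint. These give meridians $x,y$ at $p$ and $x',y'$ at $p'$, where $x,x'$ belong to one piece and $y,y'$ to the other. Each piece remains connected when its nodes are deleted, so there are $g,h\in\pi$ with
\[g^{-1}xg=(x')^{\pm1}\qquad\text{and}\qquad h^{-1}yh=(y')^{\pm1}.\]
Take four unused elements $c_l$, and name them $\mathbf u,\mathbf v,\mathbf w,\mathbf w'$. Join $p$ to $p'$ using the loop
\begin{equation}\label{word}
\mathbf u\,g\,\mathbf v\,\mathbf u\,h\,\mathbf v\,\mathbf w\,\mathbf w',
\end{equation}
and match $x$ with $x'$ and $y$ with $y'$. (Here ``used once'' refers to the assignment of a name; the letters $\mathbf u$ and $\mathbf v$ each appear twice in this one word.)

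Next, fix a based meridian $z_j$ of each $Z_j$. For $1\leq j<s$, take two unused elements $c_l$, and name them $\mathbf e_j,\mathbf e_j'$. Join an ordinary point of $Z_j$ to one of $Z_{j+1}$ using the loop $\mathbf e_j\mathbf e_j'$, along paths for which the meridians at the two ends are $z_j$ and $z_{j+1}$.

By general position, all the arcs are disjoint and embedded. Tubing along them removes every node and joins the spheres $Z_j$ into one component. Together with the $k$ components coming from $F$ and the three components of $O$, this gives an embedded surface $\U$ with $k+4$ components. It can be taken orientable when $F$ is.

\smallskip
\emph{The action.} Suppose $X$ is the connected total space of an admissible action of $\pi$. We enlarge its set of sheets in two stages.

First, let $\tau$ be a transposition of some $z_i$ in the given action. For every $j\neq i$, add a separate copy of the double cover of $S^4$ branched along $Z_j$. We call it a \emph{spare sphere}; it is a 4-sphere because $Z_j$ is unknotted. Let $\tau_j$ be its pair of sheets, and let $\tau_i$ be the pair exchanged by $\tau$. Do this for every $i$ and $\tau$. For each $j$, the pairs $\tau_j$ are now disjoint and are exactly the transpositions of $z_j$.

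Second, for each pair of nodes we add sheets on which $\pi$ acts trivially. At the same time we specify the involution assigned to each named element, denoting it by the corresponding light letter.
\begin{itemize}
\item The involution $u$ exchanges each sheet in $\supp y$ with its own new sheet.
\item The involution $v$ exchanges each sheet in $\supp x'$ with its own new sheet.
\item Choose one sheet from each transposition of $x'$ and of $y'$. The involution $w$ exchanges each chosen sheet with its own new sheet, and $w'=w$.
\end{itemize}
No new sheet is shared between two of these items or between two pairs of nodes.

Finally, choose bijections $\tau_j\to\tau_{j+1}$. Let $e_j$ exchange $\tau_j$ with $\tau_{j+1}$ for those $\tau$ for which $\tau_{j+1}$ belongs to a spare sphere. Let $e_j'$ do so for the remaining $\tau$; for these, $\tau_j$ belongs to a spare sphere. Section~\ref{routing} now gives an admissible action for $S\cup O$.

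\smallskip
\emph{The arcs are compatible.} All the words used preserve level $0$, which contains the supports of the meridians of $S$. So we may compute there, using Lemma~\ref{route}. In~\eqref{word}, the factor $ww'$ acts trivially.

A sheet $i\in\supp x$ is fixed by $u$, since $\supp x$ and $\supp y$ are disjoint. It is taken by $g$ to $ig\in\supp x'$. Then $v$ moves it to a new sheet, which $u$ and $h$ fix, and the second $v$ returns it to $ig$. A sheet $i\in\supp y$ is moved by $u$ to a new sheet, which $g$ and $v$ fix. It is returned by $u$ and taken by $h$ to $ih\in\supp y'$. This last sheet is fixed by $v$, since $\supp x'$ and $\supp y'$ are disjoint. Thus the word~\eqref{word} acts as $g$ on $\supp x$ and as $h$ on $\supp y$. It conjugates the permutation $x$ to $x'$ and the permutation $y$ to $y'$, as required.

Similarly, $e_je_j'$ takes every $\tau_j$ to $\tau_{j+1}$. For each $\tau$, one of the two involutions makes the exchange, and the other fixes the spare pair it is applied to. So the remaining arcs are also compatible.

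\smallskip
\emph{The total space is $X$.} By Lemmas~\ref{route} and~\ref{tube}, we have an admissible action for $\U$. Its total space is obtained from the disjoint union of $X$ and some 4-spheres by adding necks and then performing surgery on the loops over the arcs. We designate one neck for each loop.

A loop over an arc~\eqref{word} corresponds to a transposition of $x'$ or $y'$. Designate the neck of $w'$ belonging to its chosen sheet. One of the two lifts in the loop passes to the new sheet during $\mathbf w$ and returns through this neck during $\mathbf w'$. The other lift is on a sheet fixed by both $w$ and $w'$.

A loop over the arc from $Z_j$ to $Z_{j+1}$ corresponds to some $\tau$. Its two lifts pass through the two necks that join $\tau_j$ to $\tau_{j+1}$, one through each. Designate one of these necks.

By Lemma~\ref{route}, each loop crosses the belt sphere of its own designated neck once and misses those of all other designated necks. Lemma~\ref{cancel} shows that the surgeries have the same effect as omitting the designated necks. Once these are omitted, each new trivial sheet is attached by exactly one neck. For each $\tau$, the spare spheres form at most two chains, each attached to $X$ at one end. So the remaining necks join $X$ and the 4-spheres in the pattern of a tree. The total space is $X\#S^4\#\cdots\#S^4\cong X$.
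\end{proof}

The main theorem follows by combining the last two propositions.

\begin{mainagain}
There is a six-component knotted surface $\U\subset S^4$ such that every closed, connected, oriented, smooth 4-manifold is a cover of $S^4$ branched along $\U$, with all branching indices at most two.
\end{mainagain}

\begin{proof}
Apply Proposition~\ref{nodal} in the general case, adding an unused sphere if necessary so that $s\geq1$. Every $X$ is then the total space of an admissible action for the one nodal surface $F_+\cup F_-\cup Z_1\cup\dots\cup Z_s$. Now apply Proposition~\ref{embedded} with $k=2$.
\end{proof}

For Theorem~\ref{orientable}, we use the signature formula of Viro~\cite{Viro}. If $X$ is a cover of $S^4$ branched along a knotted surface with components $\K_i$, then
\begin{equation}\label{viro}
\sign(X)=-\sum_i\Big(\sum_k\frac{k^2-1}{3k}\Big)e(\K_i),
\end{equation}
where the inner sum runs over the lengths $k$ of the cycles of a meridian of $\K_i$.

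\begin{proof}[Proof of Theorem~\ref{orientable}]
The orientable cases of Propositions~\ref{nodal} and~\ref{embedded} give an orientable surface $\U_0$ along which every manifold of signature zero is a branched cover. Conversely, an orientable surface in $S^4$ has normal Euler number zero. By~\eqref{viro}, every cover branched along $\U_0$ has signature zero.
\end{proof}

Recall from~\cite{MZ} that a bridge trisection divides $(S^4,\K)$ into three 4-balls containing trivial disk systems. These meet in pairs along 3-balls containing trivial tangles, and all three meet in the bridge sphere. The lifting argument below is the standard one, used for double covers in~\cite{MZ}.

\begin{proof}[Proof of Corollary~\ref{graphs}]
Let $\mathcal T$ be a bridge trisection of $\U$, with $n$ bridge points. By van Kampen's theorem, meridians $m_1,\dots,m_n$ of these points in the bridge sphere generate $\pi_1(S^4\setminus\U)$. Hence, in a connected cover, every piece of $\mathcal T$ has connected preimage.

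Suppose the branching indices are at most two. Cut a 4-ball of $\mathcal T$ along disjoint 3-balls that exhibit its disks as boundary parallel. This shows that its preimage is a union of 4-balls glued in pairs along disjoint 3-balls in their boundaries, and so is a 1-handlebody. In the same way, each tangle ball lifts to a 3-dimensional handlebody. Thus $\mathcal T$ lifts to a (possibly unbalanced) trisection in the sense of~\cite{GK}, and Theorem~\ref{main} gives the first assertion.

For the second, take a finite presentation of $\pi_1(S^4\setminus\U)$ on $m_1,\dots,m_n$, and read its relators as words in the colors. An $n$-colored graph satisfying these words is the same as a transitive action on a finite set in which each $m_i^2$ acts trivially. Every meridian is conjugate to some $m_i^{\pm1}$, so these are exactly the transitive admissible actions. Their total spaces are closed, connected, oriented, smooth 4-manifolds, and all of them occur by Theorem~\ref{main}.
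\end{proof}

\begin{remark}\label{five}
If larger branching indices are allowed, then five components suffice. In Section~\ref{routing}, omit $\pd\Delta_b$, let $a$ permute the levels cyclically, and put $t_l=a^l$. The $(m+1)$-fold cyclic cover of a 4-ball branched along an unknotted sphere in its interior is $S^4$ with $m+1$ balls removed. So the effect of $a$ is again a connected sum with 4-spheres, and the rest of the argument is unchanged.
\end{remark}

\section{The examples $\CP^2$ and $S^1\times S^3$}\label{examp}

We finish with two manifolds that account for the different kinds of components of $\U$.

For $X=\CP^2$, we may take $\Sigma$ in Lemma~\ref{surface} to be a line, with $n_+=3$ and $n_-=4$. Then $R_+$ is the line summed with three copies of $P^+$ and two of $P^-$, and it covers $F_+$ three times. The surface $R_-$ is the sum of two copies of $P^+$ and four of $P^-$, and it covers $F_-$ four times. The total Euler number is $3-4=-\sign(\CP^2)$. Both signs of Euler number are forced: applying~\eqref{viro} to $\CP^2$ and to $\overline{\CP}{}^2$ shows that any universal surface has a component with $e<0$ and a component with $e>0$. Both are nonorientable.

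For $X=S^1\times S^3$, which is parallelizable, no characteristic surface is needed. Proposition~\ref{uniform} gives a branched immersion whose critical set consists of spheres. This example imposes a different constraint. A $d$-fold cover branched along a surface with components $\K_i$ has
\[\chi(X)=2d-\sum_i(d-d_i)\chi(\K_i),\]
where $d_i\geq1$ is the number of cycles of a meridian of $\K_i$. If the surface consisted only of two nonorientable components, then each would have $\chi(\K_i)\leq1$, giving $\chi(X)\geq2d-2(d-1)=2$. But $\chi(S^1\times S^3)=0$.

Thus every universal surface has at least three components. In particular, there is no connected universal surface, although there are universal knots in $S^3$. By Remark~\ref{five}, the least number of components of a universal surface is three, four, or five.

\end{document}
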